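# Central $L$-values and quaternionic periods for $\mathrm{GL}_4\times\mathrm{GL}_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi\otimes\sigma$ be a unitary cuspidal representation of $\mathrm{GL}_4\times\mathrm{GL}_2$ over a number field, with trivial product of central characters. We prove exact formulae of Ichino–Ikeda type for the generalized Shalika period and the linear period of its transfers to the groups $\mathrm{GL}_2(D)\times D^\times$, where $D$ is a quaternion algebra. We also show that each period is non-zero for some $D$, necessarily unique, if and only if the corresponding central $L$-value is non-zero. Nothing is assumed about ramification or temperedness.

## 1. Introduction

The formulae of Waldspurger [Wa] and Ichino [Ic] express the square of a toric or trilinear period as a central $L$-value times local integrals of matrix coefficients. In both cases the period is non-zero on at most one quaternionic inner form. Conjectures of Gan–Gross–Prasad [GGP], Ichino–Ikeda [II], Liu [Li], Sakellaridis–Venkatesh [SV] and Wan–Zhang [WZ] predict the same behaviour for many other periods. We prove these predictions for two periods attached to $\mathrm{GL}_4\times\mathrm{GL}_2$.

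### 1.1. The Shalika and linear periods

Let $F$ be a number field with adele ring $\mathbb A$, and fix a non-trivial character $\psi$ of $F\backslash\mathbb A$. Let $D$ be a quaternion algebra over $F$, possibly split, with reduced trace $\mathrm t$ and reduced norm $\mathrm n$. Put $G=\mathrm{GL}_2(D)$ and $PD^\times=D^\times/\mathrm{GL}_1$, and embed $D^\times$ diagonally in $G$. Let $N$ be the group of matrices $n=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$, with the character $\psi(n)=\psi(\mathrm t x)$.

For cusp forms $\varphi$ on $G(\mathbb A)$ and $\Psi$ on $D_{\mathbb A}^\times$ with inverse central characters, set $\varphi_N(g)=\int_{[N]}\varphi(ng)\bar\psi(n)\,dn$ and
$$\mathcal S_D(\varphi,\Psi)=\int_{[PD^\times]}\varphi_N(h)\Psi(h)\,dh,\qquad \mathcal P_D(\varphi,\Psi)=\int_{[PD^\times]}\int_{[D^\times]}\varphi\begin{pmatrix}xh&\\&h\end{pmatrix}\Psi(h)\,dx\,dh .$$

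Let $\pi$ and $\sigma$ be unitary cuspidal representations of $\mathrm{GL}_4(\mathbb A)$ and $\mathrm{GL}_2(\mathbb A)$ with $\omega_\pi\omega_\sigma=1$. We write $\pi_D$ and $\sigma_D$ for their Jacquet–Langlands transfers, when these exist. Put
$$\rho_{\rm Sha}=\wedge^2\otimes\mathrm{std}_2,\qquad \rho_{\rm lin}=\rho_{\rm Sha}\oplus\mathrm{std}_4\oplus\mathrm{std}_4^\vee .$$
Global $L$-functions are completed unless they carry a superscript $S$.

**Conjecture 1.1** ([GGP], [WZ]; see [CG, Conjecture 1.2]).

1. $L(\frac12,\pi\otimes\sigma,\rho_{\rm Sha})\ne0$ if and only if $\mathcal S_D$ is non-zero on $\pi_D\otimes\sigma_D$ for some $D$.
2. $L(\frac12,\pi\otimes\sigma,\rho_{\rm lin})\ne0$ if and only if $\mathcal P_D$ is non-zero on $\pi_D\otimes\sigma_D$ for some $D$.

In each case $D$ is unique.

The closest earlier work is by Cauchi and Gutierrez Terradillos [CG, Theorem 6.15 and Corollary 7.31]. They obtain both equivalences, with $D$ split, when $\pi$ and $\sigma$ are unramified at every place. One direction of their second equivalence needs further hypotheses.

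For split $D$, the implication from periods to $L$-values is treated by Yan [Ya] and by Pollack–Wan–Zydor [PWZ]. For orthogonal groups in general, Jiang–Zhang [JZ] prove that implication and a conditional converse. Mao–Wan [MW] have recently proposed a relative trace formula for orthogonal groups and proved its unit fundamental lemma.

### 1.2. Main theorems

**Theorem A.** *Conjecture 1.1 holds.*

To state the exact formulae, we use Tamagawa measures for the periods and for the Petersson products on $\mathrm{PGL}_2(D)$ and $PD^\times$. On $D^\times_{\mathbb A}$ the measure is $\zeta^*(1)^{-1}\prod_v\zeta_v(1)|\mathrm nx|_v^{-2}d^+x$, where $d^+x$ is self-dual and $\zeta^*(1)$ is the residue of $\zeta$. We factor the inner products, and we factor the measures so that almost all maximal compact subgroups have volume one. Define
$$\mathcal A_v(\varphi_v,\Psi_v)=\int_{PD_v^\times}\Big(\int_{N(F_v)}^*\langle nh\varphi_v,\varphi_v\rangle\bar\psi(n)\,dn\Big)\langle h\Psi_v,\Psi_v\rangle\,dh,$$
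$$\mathcal B_v(\varphi_v,\Psi_v)=\int_{PD_v^\times}\Big(\int_{D_v^\times}\langle\mathrm{diag}(xh,h)\varphi_v,\varphi_v\rangle\,dx\Big)\langle h\Psi_v,\Psi_v\rangle\,dh .$$
The regularized integral $\int^*$ is recalled in §2.3. With adjoint $L$-functions of degrees $15$ and $3$, put
$$\mathcal L^{\rm Sha}=\frac{\zeta(2)\zeta(3)\zeta(4)\,L(\frac12,\pi\otimes\sigma,\rho_{\rm Sha})}{L(1,\pi,\mathrm{Ad})L(1,\sigma,\mathrm{Ad})},\qquad \mathcal L^{\rm lin}=\frac{\zeta(3)\zeta(4)\,L(\frac12,\pi\otimes\sigma,\rho_{\rm lin})}{\zeta^*(1)L(1,\pi,\mathrm{Ad})L(1,\sigma,\mathrm{Ad})}.$$
Define local factors in the same way, with $\zeta_v(1)$ in place of $\zeta^*(1)$. Set $\mathcal A_v^\natural=\mathcal A_v/\mathcal L_v^{\rm Sha}$ and $\mathcal B_v^\natural=\mathcal B_v/\mathcal L_v^{\rm lin}$.

The integrals over $h$ converge absolutely if $\pi_v$ or $\sigma_v$ is tempered. Otherwise $\mathcal A_v^\natural$ and $\mathcal B_v^\natural$ are defined by analytic continuation in the exponent of $\sigma_v$. We show that they are always finite, and that they equal $1$ for unramified data.

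**Theorem B.** *Let $D$ be any quaternion algebra to which $\pi$ and $\sigma$ transfer. For all factorizable $\varphi\in\pi_D$ and $\Psi\in\sigma_D$,*
$$|\mathcal S_D(\varphi,\Psi)|^2=\frac18\,\mathcal L^{\rm Sha}\prod_v\mathcal A_v^\natural(\varphi_v,\Psi_v),\qquad |\mathcal P_D(\varphi,\Psi)|^2=\frac18\,\mathcal L^{\rm lin}\prod_v\mathcal B_v^\natural(\varphi_v,\Psi_v).$$

Up to the normalization of measures, the second formula is the refined conjecture for Model 1 of [WZ], which is stated there for tempered representations. We do not treat the unitary analogue of these periods.

### 1.3. Sketch of the proofs

The Rankin–Selberg integral of [CG] and the Siegel–Weil formula express $L(\frac12,\pi\otimes\sigma,\rho_{\rm Sha})$ through integrals over $[\mathrm{Sp}_4]$ of forms in $\pi$ against theta series of quaternion algebras. It is pointed out in [CG] that one then needs an analogue for $\mathrm{GL}_4$ of Shimizu's realization of the Jacquet–Langlands transfer.

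Theorem 4.3 serves this purpose. It identifies those integrals with sums of products $\varphi_N(h_2)\overline{\varphi'_N(h_1)}$, where $\varphi,\varphi'\in\pi_D$. We prove it by comparing two relative trace formulae, in the spirit of Mao–Rallis [MR].

Section 3 establishes smooth transfer at all places and the fundamental lemma. As in Jacquet's work on Kloosterman integrals [Ja], the main point is that transfer commutes with the Fourier transform. Section 4 isolates a single cuspidal representation, using Rankin–Selberg Hecke operators in place of the multipliers of [BLZZ].

Section 5 compares the local relative characters. It uses a global argument of the kind found in [Ha] and, following an idea of Beuzart-Plessis [BP], the Plancherel formula. Section 6 treats the Shalika period along the lines of [HK] and [Ic]. Section 7 passes to the linear period by the unfolding of Friedberg–Jacquet [FJ]; compare [SV, §9.5] and Gan's argument in [CG, Lemma 7.30].

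## 2. Preliminaries

### 2.1. Notation

In §3 and §5 we work at one place, drop it from the notation, and identify varieties with their sets of points.

- Put $G'=\mathrm{GL}_4$. Its upper unitriangular subgroup $U$ carries the character $\psi(u)=\psi(u_{12}+u_{23}+u_{34})$. On $M_2(D)$, the symbols $\mathrm{tr}$ and $\det$ denote the reduced trace and norm.
- Additive measures are self-dual. The local measures on $G$ and $G'$ are the same multiple of $|\det g|^{-4}d^+g$.
- $\mathscr S(\Omega)$ is the Schwartz space of a smooth variety $\Omega$, in the sense of [AG] at archimedean places. We use extension by zero, surjectivity of restriction to closed subvarieties, and the equality $\mathscr S(\Omega_1\cup\Omega_2)=\mathscr S(\Omega_1)+\mathscr S(\Omega_2)$ for open subsets.
- Archimedean representations are Casselman–Wallach representations. An irreducible one is an algebraically simple module over the Schwartz algebra [BK].

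### 2.2. The Weil representation

Let $H=\mathrm{Sp}_4\subset G'$ act on row vectors, with $\langle e_1,e_4\rangle=\langle e_2,e_3\rangle=1$. Put $U_H=U\cap H$. The unipotent radical $N_H$ of the Siegel parabolic consists of the elements
$$n(s):\quad e_1\mapsto e_1+s_{12}e_3+s_{11}e_4,\qquad e_2\mapsto e_2+s_{22}e_3+s_{12}e_4 .$$
Let $N_0\subset N_H$ be defined by $s_{12}=0$. Let $m(A)$ be the Levi element with upper block $A\in\mathrm{GL}_2$. The Weil representation on $\mathscr S(D^2)$ is given by
$$\omega(n(s))\phi(x)=\psi\big(-s_{11}\mathrm nx_1-s_{12}\mathrm t(x_1\bar x_2)-s_{22}\mathrm nx_2\big)\phi(x),\qquad\omega(m(A))\phi(x)=|\det A|^2\phi(xA).$$
Let $\epsilon_D=1$ if $D$ is split and $\epsilon_D=-1$ otherwise. The element $w$ which fixes $e_1,e_4$ and sends $e_2\mapsto e_3$, $e_3\mapsto-e_2$ acts by
$$\omega(w)\phi(x_1,\bar p)=\epsilon_D\int_D\phi(x_1,b)\psi(-\mathrm t(pb))\,db.\tag{2.1}$$

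An element $h=(h_1,h_2)$ of $\mathrm{GSO}(D)=(D^\times\times D^\times)/\mathrm{GL}_1$ acts on $D$ by $xh=h_1^{-1}xh_2$, with similitude $\nu=\mathrm nh_2/\mathrm nh_1$. Put $g_h=\mathrm{diag}(\nu,\nu,1,1)$ and $\omega(g_h,h)\phi(x)=|\nu|^2\phi(xh)$. This extends $\omega$ to the pairs in $\mathrm{GSp}_4\times\mathrm{GSO}(D)$ with equal similitudes. Globally, $\theta(g,h;\phi)=\sum_{x\in D^2}\omega(g,h)\phi(x)$.

### 2.3. Transfer and regularized integrals

We use the following known facts.

**Jacquet–Langlands transfer** [Ba, BR]. Discrete automorphic representations of $G$ and of its Levi subgroups have multiplicity one. They transfer injectively to discrete representations of the split forms, and $\pi_D$ is cuspidal if $\pi$ is.

Locally, a generic unitary $\pi$ is induced from twists $\delta_j|\det|^{\lambda_j}$ of discrete series. One obtains $\pi_D$ by transferring the inducing data, and we put $\pi_D=0$ if the Levi subgroup does not transfer. On tempered representations the transfer preserves Godement–Jacquet $\gamma$-factors and, for our measures, the Plancherel measure $d\pi$ [AP, HII].

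**Integrals over $N$** (compare [Li]). For a Schwartz function $f$ put $f_\pi(g)=\mathrm{Tr}\,(\pi(g)\pi(f^\vee))$, where $f^\vee(g)=f(g^{-1})$. Then $f=\int f_\pi\,d\pi$.

Let $m$ be a function of uniform moderate growth on $G$, smooth on both sides. The Fourier transform of $m|_N$ is smooth on the set of non-degenerate characters, because $D^\times\times D^\times$ acts transitively there. Its value at $\psi$ is denoted $\int_N^*m(n)\bar\psi(n)\,dn$. This functional is continuous in $m$. Hence it is holomorphic in induced families and commutes with the Plancherel integral.

**Integrals over $U$** ([LM, §2], [BP, §2.14], [Wal, Chapter 15]). Similarly one defines $W_{f,\pi}(g)=\int_U^*f_\pi(ug)\bar\psi(u)\,du$. It lies in the Whittaker model of $\pi$ and is entire in the $\lambda_j$.

List the four exponents $\mathrm{Re}\,\lambda_j$ with multiplicity, and let $\varepsilon_i$ be minus the sum of the $i$ smallest. When the central character is unitary, Whittaker functions satisfy, for all $\epsilon,M>0$,
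$$|W(tk)|\ll\delta_B^{1/2}(t)\prod_{i=1}^3|t_i/t_{i+1}|^{-\varepsilon_i-\epsilon}(1+|t_i/t_{i+1}|)^{-M}.\tag{2.2}$$
For $W_{f,\pi}$ this bound is locally uniform in $\lambda$, and the implied constant is integrable on the tempered dual. Moreover $\int_Uf(ug)\bar\psi(u)\,du=\int W_{f,\pi}(g)\,d\pi$.

For generic unitary $\pi$ we have $\varepsilon_1,\varepsilon_3<\frac12$ and $\varepsilon_2<1$. For a local component of a cuspidal representation, Kim's exterior square transfer [Ki] gives $\varepsilon_2<\frac12$.

## 3. The orbital integrals

Put $\mathscr S=\mathscr S(M_2(D))$ and $\mathscr S'=\mathscr S(M_4\times D^2)$. We write elements of $M_2(D)$ as $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and elements of $M_4$ through their rows $(w_1,\dots,w_4)$. The group $H$ acts on $\mathscr S'$ by $(g\Phi)(X)=\omega(g)\Phi(Xg)$.

Let $\mu$ denote the polynomial $\mathrm nc$ on $M_2(D)$, and the polynomial $\langle w_3,w_4\rangle$ on $M_4$. A subscript $\circ$ denotes the Schwartz functions on $\{\mu\ne0\}$. A subscript $c$ denotes the functions on whose support $\det$ lies in a compact subset of $F^\times$.

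For $b,c\in D^\times$ put $X_{b,c}=(\mathrm n(b)e_2,\ e_3,\ \mathrm n(c)e_1,\ e_4)$ and
$$O_f(b,c)=\int_{N\times N}f\Big(n_1\begin{pmatrix}0&b\\c&0\end{pmatrix}n_2\Big)\bar\psi(n_1n_2)\,dn_1dn_2,$$
$$O_\Phi(b,c)=\epsilon_D\int_{N_0\backslash H}\int_U(g\Phi)(uX_{b,c};c,b)\,\bar\psi(u)\,du\,dg .$$
The orbits are closed, so the integrals converge absolutely. We say that $f$ and $\Phi$ *match*, and write $f\leftrightarrow\Phi$, if $O_f=O_\Phi$.

### 3.1. Symmetries and explicit formulae

For $h\in\mathrm{GSO}(D)$ put $f^h(X)=f(h_1^{-1}Xh_2)$ and $\Phi^h(X)=\omega(g_h,h)\Phi(Xg_h)$. For a scalar $z$, the function $\Phi(z\,\cdot)$ is an $H$-translate of $\Phi^{(1,z)}$.

Define an involution $\vartheta$ of $G$ by
$$\vartheta\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}\bar d&-\bar b\\-\bar c&\bar a\end{pmatrix}^{-1}.$$
On $G'$, let $\vartheta(X)$ have the rows $y_j$ determined by $\langle w_i,y_j\rangle=(-1)^i\delta_{i+j,5}$. In both cases $\mathrm{tr}(X\vartheta(Y)^{-1})$ extends to a symmetric bilinear form, which on $M_4$ is $\sum_i(-1)^i\langle w_i,y_{5-i}\rangle$. Let $\mathcal F$ be the Fourier transform in the matrix variable with kernel $\psi(\mathrm{tr}(X\vartheta(Y)^{-1}))$.

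**Lemma 3.1.** *Matching is preserved by multiplication by a function of $\det$, by the action of $h$, and, on $\mathscr S_c$ and $\mathscr S'_c$, by composition with $\vartheta$.*

*Proof.* Both orbits have determinant $\mathrm n(bc)$, which gives the first claim.

Next, $X_{b,c}g_h=X_{bh,ch}$, and the factor $|\nu|^2$ in $\omega(g_h,h)$ cancels the modulus of $g_h$ on $N_0$. Thus $h$ replaces $O(b,c)$ by $O(bh,ch)$ on both sides.

Finally, put $b'=-c/\mathrm nc$, $c'=-b/\mathrm nb$ and $A=\left(\begin{smallmatrix}0&-\mathrm nb\\-\mathrm nc&0\end{smallmatrix}\right)$. Then $(c',b')A=(c,b)$, and $\vartheta(uX_{b,c}g)=u'X_{b',c'}m(A)g$ with $\psi(u')=\psi(u)$. The factor $|\det A|^2$ cancels the modulus of $m(A)$ on $N_0$. So $\vartheta$ replaces $O_\Phi(b,c)$ by $O_\Phi(b',c')$. The same holds for $O_f$ by the definition of $\vartheta$. ∎

On either side, for $p\in D$, put
$$\tilde O(p,c)=|\mathrm nc|^2\int_DO(b,c)\psi(-\mathrm t(pb))\,db,\qquad O^*(p,c)=\psi\big(\mathrm t((pc)^{-1})\big)\tilde O(p,c),$$
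the latter for invertible $p$. We abbreviate $\mu=\mathrm nc$ and $\kappa=\mathrm np$. Define the partial Fourier transforms
$$f^\sharp(a',p,c,d)=\int f\begin{pmatrix}a&b\\c&d\end{pmatrix}\psi(-\mathrm t(aa'+bp))\,da\,db,\qquad\Phi^{(1)}(p_1,\dots)=\int\Phi(w_1,\dots)\psi(\langle w_1,p_1\rangle)\,dw_1.$$
For $\xi_i=(x_i,y_i,y_i',z_i,z_i')\in D\oplus F^4$, put
$$\Phi^\sharp(p_1,w_4;\xi_1,\xi_2)=\int_{F^4}\Phi^{(1)}\big(p_1,(y_1,y_2,l_2,l_1),(z_1,z_2,m_2,m_1),w_4;x_1,x_2\big)\,\psi\Big(-\sum_i(l_iy'_i+m_iz'_i)\Big)dl\,dm.$$
In this model $m(A)$ acts through $(p_1,w_4)m(A)$ and $(\xi_1,\xi_2)A$, with the factor $|\det A|^4$. When $(\mu,\kappa)\neq(0,0)$ and $\alpha\mu+\beta\kappa=\mathrm t(pc)$, put
$$K_\Phi(p,c,\alpha,\beta)=\int_{N_H\backslash H}(g\Phi)^\sharp\big(-e_3,e_4;\ (c,\beta,0,\mu,1),\ (\bar p,1,\kappa,0,\alpha)\big)\,dg .$$

**Lemma 3.2.** *For fixed $c\in D^\times$, both orbital integrals extend to Schwartz functions of $b\in D$. The map $O$ sends each of $\mathscr S_\circ$ and $\mathscr S'_\circ$ onto $\mathscr S(D\times D^\times)$. Moreover,*
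$$\tilde O_f(p,c)=\int_Df^\sharp(c^{-1}-yp,\ p,\ c,\ cy)\,\psi(-\mathrm ty)\,dy,\tag{3.1}$$
$$\tilde O_\Phi(p,c)=\int_FK_\Phi\big(p,\ c,\ \mathrm t(pc)/\mu-\kappa x,\ \mu x\big)\,\psi(-x)\,dx.\tag{3.2}$$

*Proof.* The orbit defining $O_f$ consists of the matrices $\left(\begin{smallmatrix}xc&b+xcy\\c&cy\end{smallmatrix}\right)$. These give coordinates $(x,y,b,c)$ on $\{\mu\ne0\}$, which proves the first two claims for $f$. The substitution $a=xc$ gives (3.1).

For $\Phi$ we claim that
$$O_\Phi(b,c)=\epsilon_D\int_H\int_{F^2}(g\Phi)^{(1)}(e_2,\ e_3+x\mu e_1+ye_4,\ \mu e_1,\ e_4;\ c,b)\,\psi(-x)\,dx\,dy\,dg.\tag{3.3}$$
Integrate the right side over $N_0$ first. The variable $s_{11}$ gives the integral over $u_{34}=\mu s_{11}$, with Jacobian $|\mu|^{-1}$. By Fourier inversion, $s_{22}$ gives the integral over the first row of $U$, with Jacobian $|\mu|$. This proves (3.3).

The map $(g,\mu,x,y)\mapsto(e_2,e_3+x\mu e_1+ye_4,\mu e_1,e_4)g$ is an isomorphism from $H\times F^\times\times F^2$ onto the closed subvariety
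$$\langle p_1,w_2\rangle=1,\qquad\langle p_1,w_3\rangle=\langle p_1,w_4\rangle=0$$
of $\{\langle w_3,w_4\rangle\neq0\}$. Since $\omega$ has moderate growth, (3.3) is a composite of automorphisms, restrictions and fibre integrals of Schwartz functions. The first two claims for $\Phi$ follow.

By (2.1) and (3.3),
$$\tilde O_\Phi(p,c)=|\mu|^2\int_H\int_{F^2}(g\Phi)^{(1)}(-e_3,\ e_2+\beta e_1+ye_4,\ \mu e_1,\ e_4;\ c,\bar p)\,\psi(-x)\,dx\,dy\,dg,$$
where $\beta=\mu x$. Integrate over $N_H$ and $y$ first, using the variables
$$l_1=y+s_{12}+\beta s_{11},\quad l_2=s_{22}+\beta s_{12},\quad m_1=\mu s_{11},\quad m_2=\mu s_{12}.$$
The Jacobian cancels $|\mu|^2$. The phase coming from $\omega$ is $\psi(-m_1-\alpha m_2-\kappa l_2)$, with $\alpha=\mathrm t(pc)/\mu-\kappa x$. This gives (3.2). ∎

**Proposition 3.3.** *If $f\leftrightarrow\Phi$, then $\mathcal Ff\leftrightarrow\mathcal F\Phi$, and*
$$\int_Nf(n)\bar\psi(n)\,dn=\int_{U_H\backslash H}\int_U(g\Phi)(u;0,1)\,\bar\psi(u)\,du\,dg.\tag{3.4}$$

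*Proof.* Translating the variables in (3.1) and (3.2) gives
$$O_f^*(p,c)=\int f^\sharp(-yp,p,c,p^{-1}+cy)\psi(-\mathrm ty)\,dy,$$
$$O_\Phi^*(p,c)=\int K_\Phi\big(p,c,-\kappa x,\mathrm t(pc)/\kappa+\mu x\big)\psi(-x)\,dx.$$
Fourier inversion shows that $(\mathcal Ff)^\sharp(a',p,c,d)=f^\sharp(-\bar d,\bar c,-\bar p,\bar a')$ and
$$(\mathcal F\Phi)^\sharp(p_1,w_4;\xi_1,\xi_2)=\Phi^\sharp(-w_4,p_1;\iota\xi_1,\iota\xi_2),\qquad\iota(x,y,y',z,z')=(x,z',z,-y',-y).$$
Since $\mathcal F$ commutes with $H$, translating $g$ by $m\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ yields $K_{\mathcal F\Phi}(p,c,\alpha,\beta)=K_\Phi(\bar c,-\bar p,-\beta,-\alpha)$. Therefore
$$\tilde O_{\mathcal Ff}(p,c)=O^*_f(\bar c,-\bar p),\qquad\tilde O_{\mathcal F\Phi}(p,c)=O^*_\Phi(\bar c,-\bar p).\tag{3.5}$$
This proves the first claim. It also shows that the two formulae for $O^*$ converge absolutely and are continuous on $D^\times\times D$.

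Evaluate them at $(1,0)$. For $f$, Fourier inversion gives the left side of (3.4). For $\Phi$, the integral over $x$ sets $m_2=1$ and leaves
$$\int_{N_H\backslash H}\int_{F^3}(g\Phi)^{(1)}(-e_3,\ e_2+l_2e_3+l_1e_4,\ e_3+m_1e_4,\ e_4;\ 0,1)\,\psi(-l_2-m_1)\,dl\,dm_1\,dg.$$
The element $m\left(\begin{smallmatrix}1&r\\&1\end{smallmatrix}\right)$ replaces $-e_3$ by $-e_3+re_4$ and contributes $\psi(-r)$. Integrating over $r$ therefore gives the right side of (3.4). ∎

### 3.2. Smooth transfer

Call $f\in\mathscr S$ *negligible* if its integral against $\bar\psi$ vanishes on every left $N$-orbit in $G$, or on every right $N$-orbit. Define negligible $\Phi\in\mathscr S'$ in the same way, using the left action of $U$ on $G'$.

**Proposition 3.4.** *Let $\mathscr T$ be a subspace of $\mathscr S$ which*

- *contains $\mathscr S_\circ$, $\mathcal F\mathscr S_\circ$ and all negligible functions;*
- *is stable under multiplication by $\psi(\tau\det)$ and $\eta(\det)$, for $\tau\in F$ and $\eta\in C_c^\infty(F^\times)$;*
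- *is stable under $f\mapsto f^h$.*

*Then $\mathscr T\supset\mathscr S_c$. The same holds for $\mathscr S'$, without the third condition.*

*Proof.* Fix a partial Fourier transform, which we call a *model*. Call a Zariski open set $\Omega$ in this model *good* if $\mathscr S(\Omega)\subset\mathscr T$. Finite unions of good sets are good, so there is a largest one. Call its complement the *bad set*. We use two rules.

(a) Suppose that a polynomial in the variables common to two models vanishes on one bad set. Then it vanishes on the other, because a Fourier transform in $F^k$ preserves $\mathscr S(\Omega\times F^k)$.

(b) Consider the model in which the first of the four rows is transformed, with dual variable $p_1$. The determinant is the pairing of that row with a vector $\Delta$ depending on the other rows. Multiplication by $\psi(\tau\det)$ shows that the bad set is stable under $p_1\mapsto p_1+\tau\Delta$.

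*The space $\mathscr S'$.* Transform $w_1$ and $w_2$, with dual variables $p_1$ and $p_2$. By the first hypothesis, the bad set satisfies
$$\langle w_3,w_4\rangle=\langle p_1,p_2\rangle=\langle p_1,w_3\rangle=\langle p_1,w_4\rangle=\langle p_2,w_4\rangle=0,\qquad\langle p_2,w_3\rangle=1.$$
Thus $p_1$ and $w_4$ are orthogonal to each other and to a hyperbolic plane, so $p_1\wedge w_4=0$.

Now transform only $w_1$. By (a) and (b), the bad set satisfies $p_1\wedge w_4=\Delta\wedge w_4=0$. The action of $u_{12}$ gives $\langle p_1,w_2\rangle=1$ there, whereas $\langle\Delta,w_2\rangle=0$. If $\Delta\ne0$, then $w_4\neq0$ and $p_1\in F\Delta$, a contradiction. By (a), $\Delta$ vanishes on the bad set of the original model. Hence $\{\det\ne0\}$ is good.

*The space $\mathscr S$.* In the model $f^\sharp$, the bad set satisfies $\mathrm nc=\mathrm np=0$ and $ca'+dp=1$. In particular $c\ne0$ there. If $D$ is a division algebra, the bad set is empty, so assume that $D$ is split.

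Transforming $(b,d)$ instead of $(a,b)$ gives the equation $pa+d'c=1$. Multiplying by $\bar p$ on the left and by $\bar c$ on the right gives $cp=0$.

Now transform only the first row. Split the columns $p_1=(p',p'')$ and $\Delta=(\Delta',\Delta'')$ into upper and lower halves. By (a) and (b), the bad set satisfies
$$\mathrm nc=0,\qquad cp''=c\Delta''=0,\qquad cp'+dp''={}^t(1,0).$$
Suppose that, at one of its points, $\Delta\ne0$ and the second rows of $a$ and $c$ are independent. Then $\Delta''\ne0$, so $\Delta''$ spans $\ker c$. By (b) we may assume $p''=0$, and then $cp'={}^t(1,0)$. This is impossible, since $c$ has rank one and its second row is non-zero.

Return to the original model and use the action of $h$. At an invertible point of the bad set, $\ell a$ and $\ell c$ are dependent for every row vector $\ell$. If $c$ had rank one, the first two columns of the matrix would be dependent. Hence $c=0$, and $\{c\ne0,\ \det\ne0\}$ is good.

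Finally, let $f\in\mathscr S_c$. Since $c\neq0$ on the bad set of the model $f^\sharp$, we can write $f=f_1+f_2$ with $f_1\in\mathscr T$ and $f_2\in\mathscr S(\{c\ne0\})$. Multiplying by a function $\eta(\det)$ which equals $1$ on the support of $f$ shows that $f\in\mathscr T$. ∎

**Theorem 3.5.** *Every element of $\mathscr S_c$ matches an element of $\mathscr S_c'$, and conversely. The same holds for $\mathscr S_c\cap\mathscr S_\circ$ and $\mathscr S'_c\cap\mathscr S'_\circ$.*

*Proof.* Negligible functions match $0$. By Lemmas 3.1 and 3.2 and Proposition 3.3, the functions admitting a match satisfy the hypotheses of Proposition 3.4. Multiplying the match by a cutoff in $\det$ proves the first claim. The second follows in the same way from Lemma 3.2. ∎

**Corollary 3.6.** *Let $F$ be non-archimedean. Let $\Lambda$ be a functional on $\mathscr S_c$ with the same $N\times N$-equivariance as the orbital integrals, or a functional on $\mathscr S'_c$ with the same $U$-equivariance. Suppose that $\Lambda$ factors through $f\mapsto f_\tau$, in the matrix variable, for an irreducible representation $\tau$. If $\Lambda$ vanishes on the functions supported in $\{\mu\ne0\}$, then $\Lambda=0$.*

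*Proof.* In the second case, fix the vector in $\mathscr S(D^2)$. At any fixed level, $\Lambda$ is integration against a finite sum $m$ of matrix coefficients. Let $f$ be supported in $\{\mu\ne0\}$, and let $\chi$ be a quasi-character. By the functional equation of [GJ], the zeta integral $\int\mathcal Ff(g)\chi(\det g)m(g)\,dg$ is a meromorphic multiple of
$$\int f(g)\chi^{-1}(\det g)|\det g|^4m(\vartheta g)\,dg.$$
The latter vanishes, since $\vartheta$ preserves $\{\mu\ne0\}$. Mellin inversion gives $\Lambda(\eta(\det)\mathcal Ff)=0$ for every $\eta$.

Now apply Proposition 3.4 to the space of $f$ such that $\Lambda(\eta(\det)f^h)=0$ for all $\eta$ and $h$. In the second case, omit $h$. ∎

### 3.3. The fundamental lemma

For $\eta\in C_c^\infty(F^\times)$ define an operator on $\mathscr S_c$, and on $\mathscr S'_c$, by
$$T_\eta f(Y)=\int f(X)\,\eta\Big(\frac{\det X}{\det Y}\Big)\psi(\mathrm{tr}\,XY^{-1})\,|\det XY|^{-2}\,d^+X.$$
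On each fibre of $\det$, this equals $(\mathcal Ff_1)\circ\vartheta$, where $f_1$ is $f$ times a function of $\det$. So $T_\eta$ preserves matching.

Write $\eta=\int\hat\eta(\chi)\chi^{-1}d\chi$, where $\chi$ runs over unitary characters. For tempered $\pi$, the functional equation of [GJ] gives
$$\pi(T_\eta f)=\Big(\int\hat\eta(\chi)\,\gamma(\tfrac12,\pi\otimes\chi,\psi)\,d\chi\Big)\pi(f),\tag{3.6}$$
with the same scalar for $\pi_D$. Conjugating $T_\eta$ by $\vartheta$ replaces $\pi$ by $\pi^\vee$ in this scalar.

Let $\mathfrak T$ be the algebra generated by the $T_\eta$, their conjugates by $\vartheta$, and $f\mapsto f(-\,\cdot)$. It preserves matching. It acts on the tempered dual through an algebra of bounded continuous functions that is closed under complex conjugation.

**Theorem 3.7.** *Suppose that $F$ is non-archimedean, $D$ is split, $\psi$ has conductor $\mathcal O$, and $H(\mathcal O)$ has volume one. Let $\phi^\circ$ be the characteristic function of $M_2(\mathcal O)^2$. Then $f\leftrightarrow f\otimes\phi^\circ$ for every $f$ in the spherical Hecke algebra.*

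*Proof.* Let $\varpi$ be a uniformizer and $q$ the order of the residue field. First take $f=\mathbf 1_{M_4(\mathcal O)}$ and $\Phi=f\otimes\phi^\circ$. Both are fixed by $\mathcal F$. By (3.5), it suffices to compare $\tilde O(p,c)$ when $m:=\mathrm{val}\,\mu\le\mathrm{val}\,\kappa$. Both sides vanish unless $p$ and $c$ are integral, which we assume.

By the Iwasawa decomposition, $K_\Phi$ counts the lattices of integral vectors in $F\xi_1+F\xi_2$ that contain $\mathcal O\xi_1+\mathcal O\xi_2$, each weighted by its index. Since one coordinate of $\xi_2$ is $1$, such a lattice is spanned by $\xi_2$ and $\varpi^{-k}(\xi_1-\beta\xi_2)$. Thus
$$K_\Phi=\mathbf 1(\alpha,\beta\in\mathcal O)\sum_{k=0}^mq^k\,\mathbf 1\big(c\equiv\beta\bar p,\ \alpha\beta\equiv1\bmod\varpi^k\big).$$
In (3.2), the $k$-th term is invariant under $x\mapsto x+\varpi^{k-m}\mathcal O$, so only $k=m$ contributes. If $m=0$, both (3.1) and (3.2) equal $1$. Assume now that $m\ge1$.

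Suppose that $p\equiv0\bmod\varpi$. Then $ca'+dp=1$ has no integral solution, so (3.1) vanishes. If the $m$-th term is non-zero at $x$, then $c\equiv0\bmod\varpi$ and $m\ge2$. Replacing $x$ by $x+t$, with $t\in\varpi^{-1}\mathcal O$, changes $\alpha\beta$ by
$$t\,\mathrm t\big(p(c-\beta\bar p)\big)-t^2\mu\kappa\in\varpi^m\mathcal O.$$
The other conditions are also preserved. Hence (3.2) vanishes as well.

Otherwise, the action of $\mathrm{SL}_2(\mathcal O)^2$ reduces us to $p=\mathrm{diag}(1,\kappa)$. In (3.1), the first column of $y$ contributes $\psi(-c_{22}/\mu)$. The second column contributes $q^m$ if the second row and second column of $c^{-1}$ are integral, and $0$ otherwise. Thus
$$\tilde O_f(p,c)=q^m\,\psi(-c_{22}/\mu)\,\mathbf 1(c_{11},c_{12},c_{21}\in\varpi^m\mathcal O).$$
In (3.2), the congruence $c\equiv\beta\bar p$ imposes the same conditions on $c$, together with $x\in c_{22}/\mu+\mathcal O$. Then $\alpha\equiv c_{11}/\mu$ is integral and $\alpha\beta\equiv1$. So $\tilde O_\Phi=\tilde O_f$.

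Multiplying by $\mathbf 1_{\mathcal O^\times}(\det)$ gives the theorem for the unit element. For Satake parameters $x_i$ and $z=q^{-s}$, we have
$$\gamma(\tfrac12+s,\pi,\psi)=q^{-2}z^4x_1x_2x_3x_4\,\exp\Big(\sum_{k\ge1}\frac{q^{-k/2}-q^{k/2}}k\sum_i(x_iz)^{-k}\Big)$$
as Laurent series in $z^{-1}$. The coefficients of this series and of the one for $\pi^\vee$ generate all symmetric Laurent polynomials. By (3.6), applying $\mathfrak T$ to the unit element therefore produces the whole Hecke algebra. ∎

## 4. The global comparison

Let $\mathsf A=\mathbb R_{>0}$, embedded in the centre at the archimedean places, and put $[G]^1=\mathsf A\,G(F)\backslash G(\mathbb A)$. Normalize the measure on $\mathsf A$ so that $[G']^1$ has volume one. Then $[G]^1$ has volume one, since the Tamagawa numbers agree. The group $H(\mathbb A)$ carries its Tamagawa measure.

We use test functions $f=\otimes f_v$ and $\Phi=\otimes\Phi_v$ with $f_v\in\mathscr S_c$ and $\Phi_v\in\mathscr S_c'$. Outside a finite set $S$, we require the hypotheses of Theorem 3.7 and take the unit elements. A test function is *regular* if one of its finite components is supported in $\{\mu\ne0\}$. Put
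$$P_f(g)=\int_{[N]}\int_{\mathsf A}\sum_{\gamma\in G(F)}f(an\gamma g)\bar\psi(n)\,da\,dn.$$
This is a Schwartz function on $[G]^1$. Define $P_\Phi$ in the same way from $G'$ and $U$; it takes values in $\mathscr S(D_{\mathbb A}^2)$. Set
$$\mathcal J(f)=\int_{[N]}P_f(n)\bar\psi(n)\,dn,\qquad\mathcal I(\Phi)=\int_{[H]}\theta\big(g,1;P_\Phi(g)\big)\,dg.$$

**Lemma 4.1.** *For regular test functions, each of $\mathcal J(f)$ and $\mathcal I(\Phi)$ is given by the absolutely convergent expression*
$$\sum_{b,c\in D^\times}\int_{\mathsf A}\prod_vO_v(ab,ac)\,da.$$

*Proof.* For $\mathcal J$ this is the Bruhat decomposition.

The orbits of $U(F)\times H(F)$ on the invertible matrices with $\mu\ne0$ are represented by $(\lambda e_2,e_3,\mu e_1,e_4)$, with $\lambda,\mu\in F^\times$. Each stabilizer projects isomorphically onto $N_0$, on which $\psi$ becomes $\psi(\mu s_{11}+\lambda s_{22})$. After unfolding, the integral over $[N_0]$ selects the terms $(c,b)$ of the theta series with $\mathrm nc=\mu$ and $\mathrm nb=\lambda$.

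Since $\prod_v\epsilon_{D_v}=1$, we obtain the stated expression. By Theorem 3.5, its absolute convergence follows from the case of $\mathcal J$. ∎

Let $\pi$ be cuspidal on $[G']^1$ and unramified outside $S$. Denote by $\mathrm{pr}_\pi$ the orthogonal projection onto $\pi$ or onto $\pi_D$. It is zero on $[G]^1$ if $\pi_D$ does not exist.

**Lemma 4.2.** *There are spherical Hecke operators $t_y$, supported away from $S$, such that $t_yP\to\mathrm{pr}_\pi P$ in the Schwartz topology as $y\to\infty$. This holds for every Schwartz function $P$ on $[G]^1$ or $[G']^1$ that is unramified outside $S$.*

*Proof.* Define Hecke operators $t(\mathfrak a)$ by requiring that $\sum_{\mathfrak a} t(\mathfrak a)\mathrm N\mathfrak a^{-s}$ act on any unramified $\pi'$ by $L^S(s,\pi'\times\pi^\vee)$. Each local factor is a product of four shifted standard factors. So Tamagawa's identity bounds the $L^1$-norm of $t(\mathfrak a)$, and the heights of the points of its support, by a fixed power of $\mathrm N\mathfrak a$.

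Choose $w\in C_c^\infty(\mathbb R_{>0})$ with integral $1$. Let $R$ be the residue of $L^S(s,\pi\times\pi^\vee)$ at $s=1$, and put
$$t_y=(Ry)^{-1}\sum_{\mathfrak a}w(\mathrm N\mathfrak a/y)\,t(\mathfrak a).$$
By Mellin inversion, the eigenvalue of $t_y$ on $\pi$ tends to $1$.

Let $\pi'$ be any other member of the $L^2$-spectrum at the level of $P$. We use §2.3 and the Mœglin–Waldspurger description of the discrete spectrum. They show that $L^S(s,\pi'\times\pi^\vee)$ is a product of entire Rankin–Selberg $L$-functions of cuspidal pairs, with bounded real shifts and bounded finite conductors.

Let $\lambda(\pi')$ be the infinitesimal character. Moving the contour to the left and using the functional equation, we bound the eigenvalue by
$$O_M\big(y^{-M}(1+\|\lambda(\pi')\|)^{C_M}\big)\qquad\text{for every }M.$$

Let $P'$ be any derivative of $P-\mathrm{pr}_\pi P$. All derivatives of $P'$ are square integrable, so $\|t_yP'\|_2\ll y^{-M}$ for every $M$. Write $\|\cdot\|_{2,k}$ for the $L^2$-norm after multiplication by the $k$-th power of the height. The bounds on $t(\mathfrak a)$ give $\|t_yP'\|_{2,2k}\ll y^{C_k}$. Hence
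$$\|t_yP'\|_{2,k}^2\le\|t_yP'\|_2\,\|t_yP'\|_{2,2k}\longrightarrow0.$$
By the Sobolev inequality, these seminorms define the Schwartz topology. ∎

Define $\mathcal J_\pi(f)$ and $\mathcal I_\pi(\Phi)$ by replacing $P_f$ and $P_\Phi$ by their images under $\mathrm{pr}_\pi$. Summing over an orthonormal basis of $\pi_D$, we have
$$\mathcal J_\pi(f^h)=\sum_\varphi\big(\pi_D(f^\vee)\varphi\big)_N(h_2)\,\overline{\varphi_N(h_1)}.\tag{4.1}$$

**Theorem 4.3.** *If $f$ and $\Phi$ are regular and match at every place, then*
$$\mathcal J_\pi(f^h)=\mathcal I_\pi(\Phi^h)\qquad\text{for all }h\in\mathrm{GSO}(D)(\mathbb A).$$

*Proof.* By Lemma 3.1, after enlarging $S$, we may take $h=1$. Let $t_y$ act by right convolution in the matrix variable. Theorem 3.7 and Lemma 4.1 give $\mathcal J(t_yf)=\mathcal I(t_y\Phi)$. Now let $y\to\infty$ and apply Lemma 4.2. ∎

## 5. Local relative characters

### 5.1. The Bernstein centre

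At a finite place $v$, an element $z$ of the Bernstein centre of $G'$ defines one for $G$ by transfer of cuspidal supports. It acts on $\pi_D$ and on $\pi$ by the same scalar.

**Lemma 5.1.** *If $f_v\in\mathscr S_c$ matches $\Phi_v\in\mathscr S_c'$, then $zf_v\leftrightarrow z\Phi_v$.*

*Proof.* Choose two further finite split places $u$ and $v_0$. Let $e$ be the projector onto a supercuspidal Bernstein component at $u$.

There is $f_u=ef_u$ with $\int_Nf_u(n)\bar\psi(n)\,dn\ne0$. Indeed, start with such a function satisfying $f_u(1)\ne0$. The Fourier transform of its restriction to $N$ is non-zero at some non-degenerate character, which we conjugate to $\psi$. By the proof of (3.4), $O_{f_u}\neq0$. Choose $\Phi_u\leftrightarrow f_u$.

Fix a rational point $\gamma=(b,c)$, and take $S$ so large that $b$ and $c$ are units outside $S$. At $v_0$, take a matching pair supported in $\{\mu\neq0\}$ whose orbital integral is the characteristic function of a small neighbourhood of $\gamma$. At the remaining places of $S$, take matching pairs whose orbital integrals are non-negative and positive at $\gamma$.

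After applying $e$, only cuspidal representations of $G'$ and their transfers contribute. On each of them, $ze$ acts by the same scalar on the two sides. So Theorem 4.3 gives $\mathcal J(zef)=\mathcal I(ze\Phi)$. Shrink the neighbourhood at $v_0$. Lemma 4.1 and dominated convergence give
$$O_{zf_v}(\gamma)\,O_{f_u}(\gamma)=O_{z\Phi_v}(\gamma)\,O_{e\Phi_u}(\gamma).$$
Taking $z=1$ and varying the pair at $v$ shows that $O_{f_u}(\gamma)=O_{e\Phi_u}(\gamma)$. Hence $O_{zf_v}=O_{z\Phi_v}$ at all rational points where $O_{f_u}\ne0$. These points are dense at $v$ by weak approximation. ∎

### 5.2. The character identity

For a generic unitary representation $\pi$ of $G'$, put
$$J_\pi(f)=\int_N^*f_{\pi_D}(n)\bar\psi(n)\,dn,\qquad I_\pi(\Phi)=\int_{U_H\backslash H}\big(\omega(g)W_{\Phi,\pi}(g)\big)(0,1)\,dg.$$
Here $W_{\Phi,\pi}$ takes values in $\mathscr S(D^2)$.

On the torus $\mathrm{diag}(t_1,t_2,t_2^{-1},t_1^{-1})$ put $a=t_1/t_2$ and $b=t_2^2$. By (2.2), the integrand of $I_\pi$, including the modulus factor, decays rapidly at infinity and is
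$$O\big(|a|^{1-\varepsilon_1-\varepsilon_3-\epsilon}\,|b|^{1-\varepsilon_2-\epsilon}\big).$$
So $I_\pi$ converges absolutely, and locally uniformly in the exponents.

**Theorem 5.2.** *If $f\in\mathscr S_c$ matches $\Phi\in\mathscr S_c'$, then $J_\pi(f)=I_\pi(\Phi)$ for every generic unitary $\pi$.*

*Proof.* Let $z$ lie in the Bernstein centre if $F$ is non-archimedean, and in $\mathfrak T$ otherwise. Apply (3.4) to $zf\leftrightarrow z\Phi$, and expand both sides as in §2.3. We obtain
$$\int z(\pi^\vee)\big(J_\pi(f)-I_\pi(\Phi)\big)\,d\pi=0.$$

The functions $z(\pi)$ form a self-adjoint algebra, and they separate tempered representations. At a finite place this is because a generic representation is determined by its cuspidal support. At an archimedean place they determine each $\gamma(s,\pi\otimes\chi,\psi)$. The zeros of this factor in $\mathrm{Re}\,s\le0$ are the poles of $L(s,\pi\otimes\chi)$, and these poles determine the Langlands parameter.

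By the Stone–Weierstrass theorem, the finite measure $(J_\pi(f)-I_\pi(\Phi))\,d\pi$ is zero. Continuity gives the identity for all tempered $\pi$. In general, multiply the real exponents of $\pi$ by a complex parameter $t$. Both sides are holomorphic near the strip $|\mathrm{Re}\,t|\le1$, and they agree for imaginary $t$. ∎

### 5.3. The local zeta integral

Now let $\pi$ and $\sigma$ be local components of the representations in §1.1. If $\sigma$ is not tempered, it is the member with $t=t_0\in(0,\frac12)$ of a family $\sigma_t=\chi|\cdot|^t\times\chi|\cdot|^{-t}$, with $\chi$ unitary.

Let $I(s,\sigma)$ be the space of smooth functions $\mathbf f:\mathrm{GSp}_4\to\sigma$ which transform under the Klingen parabolic by
$$\mathbf f(n\,\mathrm{diag}(a,r,d)\,g)=|a/d|^{s+1/2}\sigma(r)\mathbf f(g).$$
Extend $\mathbf f\in I(\frac12,\sigma)$ to a flat section $\mathbf f_s$. Let $W_{\mathbf f_s}$ be its composite with the $\bar\psi$-Whittaker functional of $\sigma$. The local integral of [CG] is
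$$Z(s,W,\mathbf f)=\int_{F^\times U_H\backslash\mathrm{GSp}_4}W(g)W_{\mathbf f_s}(g)\,dg.$$
The bounds of §2.3 do not exclude a pole of the local $L$-factor at $s=\frac12$. The next lemma allows for this.

**Lemma 5.3.** *The quotient $Z(s,W,\mathbf f)/L(s,\pi\otimes\sigma,\rho_{\rm Sha})$ is holomorphic at $s=\frac12$. Its value $Z^\natural$ there is a non-zero continuous bilinear form. If $\sigma=\sigma_{t_0}$ and $\mathbf f$ varies holomorphically with $t$, the quotient is holomorphic in $(s,t)$ near $(\frac12,t_0)$.*

*Proof.* Put $\tilde W(a,b,k)=|a|^{-3}|b|^{-2}W(\mathrm{diag}(ab,b,1,a^{-1})k)$. Let $|b|^{1/2}\tilde{\mathbf f}(b,k)$ be the Kirillov function of $\mathbf f(k)$. The Iwasawa decomposition gives
$$Z=\int_K\iint\tilde W(a,b,k)\,\tilde{\mathbf f}(b,k)\,|a|^{2s}|b|^s\,d^\times a\,d^\times b\,dk.$$
Convolution along simple root groups multiplies $\tilde W(a,b,1)$ by arbitrary Schwartz functions of $a$ and of $b$. Also, $\mathbf f$ can be concentrated near the coset of $k=1$. So at any point where the integrals are holomorphic, they do not all vanish. If $\sigma$ is tempered, (2.2) gives convergence at $s=\frac12$, the $L$-factor is finite there, and we are done.

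Consider now $\sigma_t$, and put $z_0=\frac12-t_0$. For generic $t$, and for $t$ near $t_0$,
$$\tilde{\mathbf f}(b,k)=\sum_\pm\chi(b)|b|^{\pm t}\phi_\pm(b,k),$$
where the $\phi_\pm$ are Schwartz in $b$ and can be prescribed freely at $k=1$. By [JS, §4], $\tilde W$ is a finite sum of Schwartz functions times finite functions of $(a,b)$ taken from a fixed finite set. Hence $Z$ is meromorphic in $(s,t)$, with polar lines of the forms $s=\mathrm{const}$ and $s\pm t=\mathrm{const}$.

Let $m$ be the largest order of a pole at $z=z_0$ of $\int\tilde W(1,b,1)\chi(b)|b|^zd^\times b$, as $W$ varies. Let $\ell$ be the line $s-t=z_0$. We claim that, at a point of $\ell$ lying on no other polar line, $(s-t-z_0)^mZ$ is holomorphic and is non-zero for some data.

For fixed $(a,k)$, the function $\tilde W(a,b,k)\phi_-(b,k)$ has the form $\tilde W'(1,b,1)$. This gives holomorphy. For non-vanishing, choose $W$ attaining the order $m$, take $\phi_+=0$ at $k=1$, and localize in $(a,k)$ as above. This proves the claim. By (2.2), it applies at $(\frac12,t_0)$.

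It remains to identify $m$. Since $\omega_\pi\chi^2=1$, twisting by $\chi$ turns $Z$ into the local Rankin–Selberg integral for $\mathrm{SO}_6\times\mathrm{GL}_2$. By [Ka], together with the comparison with Artin factors in [He],
$$Z(1-s,W,M^*(s)\mathbf f_s)\doteq\gamma(s+t,\wedge^2\pi\otimes\chi,\psi)\,\gamma(s-t,\wedge^2\pi\otimes\chi,\psi)\,Z(s,W,\mathbf f).$$
Here $\doteq$ is equality up to a nowhere vanishing holomorphic factor, and $M^*$ is the normalized intertwining operator.

At a generic point of $\ell$, the operator $M^*(s)$ is bijective. Indeed, two of its three rank-one factors have generic parameter, and the third has parameter $-2t_0\in(-1,0)$. The point $(1-s,t)$ lies on no polar line, since $1-z_0>\frac12$. So the left side is holomorphic and not identically zero there.

Therefore $m$ is the order of vanishing of $\gamma(z,\wedge^2\pi\otimes\chi,\psi)$ at $z_0$. This is the order of the pole of $L(z,\wedge^2\pi\otimes\chi)$ at $z_0$, and the lemma follows. ∎

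Let $m$ now denote a matrix coefficient of $\sigma_D$, and let $\phi\in\mathscr S(D^2)$. By the local Shimizu correspondence [Sh], the formula
$$W_{\mathbf f}(g)=\int_{\mathrm nx=\nu(g)}\big(\omega(g,(1,x))\phi\big)(0,1)\,m(x)\,dx\tag{5.1}$$
defines a section $\mathbf f=\mathbf f(\phi,m)\in I(\frac12,\sigma)$. The measure comes from the norm one group $D^1$.

The group of pairs $(g,x)$ with $\nu(g)=\mathrm nx$, modulo scalars, fibres over $PD^\times$ with fibre $H$. It also fibres over an open subgroup of $\mathrm{PGSp}_4$ with fibre $D^1$. We factor the Tamagawa measures so that the two fibrations give the same local measure.

Write $Z^\natural(\Phi,m)$ for the value of the bilinear form $(W,\phi)\mapsto Z^\natural(W,\mathbf f(\phi,m))$ on $W_{\Phi,\pi}\in\pi\,\hat\otimes\,\mathscr S(D^2)$.

**Proposition 5.4.** *If $f\leftrightarrow\Phi$, then*
$$\frac1{L(\frac12,\pi\otimes\sigma,\rho_{\rm Sha})}\int_{PD^\times}J_\pi(f^{(1,x)})\,m(x)\,dx=Z^\natural(\Phi,m).\tag{5.2}$$
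*The integral converges absolutely if $\sigma$ is tempered, and for $\sigma_t$ if $|\mathrm{Re}\,t|<\frac12-\varepsilon_2$. In the latter case, the left side continues holomorphically to $t=t_0$. In particular $\mathcal A^\natural$ is well defined, and it equals $1$ for unramified data.*

*Proof.* Lemma 3.1 and Theorem 5.2 give $J_\pi(f^{(1,x)})=I_\pi(\Phi^{(1,x)})$. Integrate against $m$ and interchange the two fibrations. The result is the zeta integral at $s=\frac12$.

To justify the interchange when $D$ is split, bound $|m|$ by the positive spherical function with the same real exponent, and apply (2.2). When $D$ is not split, $PD^\times$ is compact. The continuation follows from Lemma 5.3.

Given $\varphi\in\pi_D$, there is a Schwartz function $f$ with $f_{\pi_D}(g)=\langle g\varphi,\varphi\rangle$. Averaging over the centre and cutting off in $\det$, we may take $f\in\mathscr S_c$. It has a match by Theorem 3.5, and the integral in (5.2) is then $\mathcal A$.

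For unramified data use Theorem 3.7. We have $W_{\mathbf 1_K,\pi}(1)=\zeta(2)\zeta(3)\zeta(4)/L(1,\pi,\mathrm{Ad})$ by [LM]. On normalized spherical vectors, $Z^\natural=L(1,\sigma,\mathrm{Ad})^{-1}$ by [CG, §3.4]. Hence $\mathcal A^\natural=1$. ∎

## 6. The Shalika period and the degree 12 $L$-value

Twisting $\pi$ by $|\det|^{it}$ and $\sigma$ by $|\det|^{-2it}$ changes none of the quantities attached to the Shalika period. We may therefore assume that $\omega_\pi$ is trivial on $\mathsf A$.

### 6.1. Eisenstein series and theta lifts

Let $E(\mathbf f)$ be the Klingen Eisenstein series at $s=\frac12$. This point lies on the unitary axis, so the series is holomorphic there. Let $\varphi\in\pi$ have Whittaker function $\prod W_v$, and let $\mathbf f=\otimes\mathbf f_v$, with normalized spherical data outside $S$. Then [CG, Proposition 3.2 and Theorem 3.5] and Lemma 5.3 give
$$\int_{[\mathrm{PGSp}_4]}\varphi(g)E(\mathbf f)(g)\,dg=\frac{L(\frac12,\pi\otimes\sigma,\rho_{\rm Sha})}{L^S(1,\sigma,\mathrm{Ad})}\prod_{v\in S}Z_v^\natural(W_v,\mathbf f_v).\tag{6.1}$$

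For $\Psi,\Psi'\in\sigma_D$ put $\boldsymbol\Psi(h)=\Psi(h_2)\overline{\Psi'(h_1)}$. Define
$$\Theta(\phi,\boldsymbol\Psi)(g)=\int_{[\mathrm{SO}(D)]}\theta(g,h'h;\phi)\,\boldsymbol\Psi(h'h)\,dh',\qquad\nu(h)=\nu(g),$$
and extend this function to $\mathrm{GSp}_4(\mathbb A)$ by left invariance under $\mathrm{GSp}_4(F)$. With Tamagawa measures, Fubini's theorem gives
$$\int_{[PD^\times]^2}\boldsymbol\Psi(h)\int_{[H]}\varphi(gg_h)\,\theta(gg_h,h;\phi)\,dg\,dh=\int_{[\mathrm{PGSp}_4]}\varphi\cdot\Theta(\phi,\boldsymbol\Psi).\tag{6.2}$$

**Proposition 6.1.** *To each local quaternion algebra $D_v$ one can attach a subspace $R_v(D_v)\subset I(\frac12,\sigma_v)$, with the following properties.*

1. *At each place these subspaces span a dense subspace. At unramified places, the one attached to the split algebra contains the spherical vector.*
2. *If the $D_v$ are almost all split but do not come from a global algebra, then $E$ vanishes on $\otimes_vR_v(D_v)$.*
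3. *If they come from $D$, then $E(\otimes_vR_v(D_v))$ is the span of the $\Theta(\phi,\boldsymbol\Psi)$ with $K$-finite data. It is zero if $\sigma_D$ does not exist.*

*Proof.* At the centre of symmetry, the degenerate principal series of $\mathrm{GSp}_6(F_v)$ is the direct sum of the spaces $\Pi(D_v)$ of Siegel–Weil sections. The Siegel Eisenstein series vanishes on incoherent products of these spaces. On coherent products, it is twice the regularized theta integral ([HK, §4]; see [CG, §6.1]).

Garrett's pullback formula [CG, Theorem 5.2] identifies the integral of this series against a form in $\sigma$ with a Klingen Eisenstein series. The resulting section is a product of local integrals over $\mathrm{SL}_2(F_v)$. The unramified places contribute $L^S(1,\sigma,\mathrm{Ad})/\zeta^S(2)^2\ne0$.

Each local integral converges at $s=\frac12$. Indeed, on the Cartan double coset of $\mathrm{diag}(a,a^{-1})$, with $|a|\le1$, its integrand has total size $O(|a|^{2\mathrm{Re}\,s-2t_0-\epsilon})$, where $t_0=0$ for tempered $\sigma_v$. Let $R_v(D_v)$ be the image of the $K$-finite vectors of $\Pi(D_v)\otimes\sigma_v$.

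The open orbit in the pullback formula is an $\mathrm{SL}_2$-bundle over the Klingen flag variety. Sections supported on it, and approximating a delta function in the fibres, have dense image. This gives (1), and (2) is immediate.

For (3), interchange the integrals over $[\mathrm{SL}_2]$ and $[\mathrm{SO}(D)]$, using [CG, Lemma 6.3]. The inner integral is a Shimizu lift, and these lifts span $\bar\sigma_D\otimes\sigma_D$ [Sh]. They are rapidly decreasing, so the regularizing operator can be removed. ∎

**Lemma 6.2.** *Let $m(x)=\langle x\Psi,\Psi'\rangle$, and define $\mathbf f(\phi,m)$ by the adelic form of (5.1). For $K$-finite data,*
$$\Theta(\phi,\boldsymbol\Psi)=\tfrac12E(\mathbf f(\phi,m)).$$

*Proof.* By Proposition 6.1, $\Theta=E(\mathbf f')$ for some $\mathbf f'$. Its Klingen constant term is $\mathbf f=\mathbf f'+M\mathbf f'$, where $M$ is the standard intertwining operator. The functional equation $E(M\mathbf f')=E(\mathbf f')$ gives $E(\mathbf f)=2\Theta$.

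We compute $\mathbf f$ from the theta series. Only the terms with $\mathrm nx_1=0$ and $x_2\perp x_1$ survive. If $x_1\ne0$, then $x_2$ is integrated along the line $\mathbb Ax_1$. The result is invariant under the unipotent radical of the stabilizer of $x_1$, so cuspidality of $\boldsymbol\Psi$ kills it. Thus only $x_1=0$ contributes.

The Whittaker coefficient of $\mathbf f$ then selects the vectors with $\mathrm nx_2=1$. They form one orbit of $\mathrm{SO}(D)(F)$, with stabilizer $PD^\times$. Integrating $\boldsymbol\Psi$ over $[PD^\times]$ produces $m$, and we obtain (5.1). ∎

### 6.2. Proof of Theorems A and B for the Shalika period

Put
$$\mathcal J_\pi(f,\boldsymbol\Psi)=\int_{[PD^\times]^2}\mathcal J_\pi(f^h)\boldsymbol\Psi(h)\,dh,$$
and define $\mathcal I_\pi(\Phi,\boldsymbol\Psi)$ likewise.

*Non-vanishing.* Suppose that $\sigma_D$ exists. By (4.1), the first functional is non-zero exactly when $\pi_D$ exists and $\mathcal S_D$ is non-zero on $\pi_D\otimes\sigma_D$. Since $\pi$ is generic, (6.2) shows that the second is non-zero exactly when $\pi$ pairs non-trivially with some $\Theta(\phi,\boldsymbol\Psi)$.

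By Corollary 3.6, either functional, if non-zero, is non-zero on a regular test function. So Theorems 3.5 and 4.3 show that the two conditions are equivalent. Combining this with (6.1) and Proposition 6.1(3), we find for every $D$ that
$$\mathcal S_D|_{\pi_D\otimes\sigma_D}\ne0\iff L(\tfrac12,\pi\otimes\sigma,\rho_{\rm Sha})\ne0\ \text{ and }\ Z_v^\natural|_{\pi_v\otimes R_v(D_v)}\ne0\text{ for all }v.\tag{6.3}$$
The left side includes the existence of the two transfers.

Suppose that the $L$-value is non-zero. By Lemma 5.3 and Proposition 6.1(1), we can choose algebras $D_v$, almost all split, which satisfy the local conditions in (6.3). By (6.1) and Proposition 6.1(2), every such collection comes from a global algebra. This proves existence.

If two choices were possible at one place, changing only that place would give such a collection with the wrong parity. So $D$ is unique. This proves part (1) of Theorem A.

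*The formula.* We use the formula of Lapid–Mao for $\mathrm{GL}_4$ [LM, §4]. Since $[G']^1$ has volume one, it says that the Whittaker function of $\mathrm{pr}_\pi P_\Phi$ is
$$\frac{\zeta^S(2)\zeta^S(3)\zeta^S(4)}{L^S(1,\pi,\mathrm{Ad})}\prod_{v\in S}W_{\Phi_v,\pi_v}$$
times the normalized spherical data outside $S$.

Take $\Psi'=\Psi$, and enlarge $S$ so that $\Psi$ is unramified outside it. Combine (6.2), Lemma 6.2 and (6.1), extending from $K$-finite data by continuity. This gives
$$\mathcal I_\pi(\Phi,\boldsymbol\Psi)=\frac12\,\frac{\zeta^S(2)\zeta^S(3)\zeta^S(4)\,L(\frac12,\pi\otimes\sigma,\rho_{\rm Sha})}{L^S(1,\pi,\mathrm{Ad})L^S(1,\sigma,\mathrm{Ad})}\prod_{v\in S}Z_v^\natural(\Phi_v,m_v).$$

For regular $f$, Theorems 3.5 and 4.3 show that $\mathcal J_\pi(f,\boldsymbol\Psi)$ equals this expression, with each $Z_v^\natural(\Phi_v,m_v)$ replaced by the left side of (5.2). Apply Corollary 3.6, at one finite place of $S$, to the difference of the two sides. The identity then holds for all $f$.

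Finally, choose $f_v$ with $(f_v)_{\pi_{D,v}}(g)=\langle g\varphi_v,\varphi_v\rangle$. The Tamagawa number of $\mathrm{PGL}_2(D)$ is $4$, whereas (4.1) uses the probability measure. Hence $\mathcal J_\pi(f,\boldsymbol\Psi)=4\,|\mathcal S_D(\varphi,\Psi)|^2$. This is the first formula of Theorem B. ∎

## 7. The linear period and the degree 20 $L$-value

Let $L=\{\mathrm{diag}(x,1)\}\cong D^\times$. The quotient $L\backslash G$ is the smooth closed variety $\mathcal Y$ of pairs $(r,r')$, consisting of a row and a column in $D^2$, with $rr'=1$.

### 7.1. The local unfolding

We work at one place and use the measure $d^\times x=|\mathrm nx|^{-2}d^+x$ on $L$. For $\xi\in\mathscr S(M_2(D))$ and $f\in\mathscr S(G)$ put
$$B=\xi|\det|^2,\qquad B^N(g)=\int_NB(ng)\psi(n)\,dn,\qquad f^L(g)=\int_Lf(xg)\,d^\times x.$$
The function $\int_LB^N(xg)\,d^\times x$ is the Fourier transform of $\xi$ in its first row, restricted to $\mathcal Y$. Write $f\sim B$ if this function equals $f^L$.

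Both constructions map onto $\mathscr S(\mathcal Y)$. So every $f$ is related to some $B$, and conversely. The relation is preserved by left translation by the diagonal $D^\times$.

The matrix coefficients of $\pi_D$ are bounded by a positive spherical function whose exponents are less than $\frac12$ in absolute value. By the Cartan decomposition, this function is integrable over $L$ and against $|B|$. Together with the functional equation of spherical functions, this justifies the interchanges below. It also shows that $\pi_D(B)$ preserves smooth vectors.

**Lemma 7.1.** *If $f_i\sim B_i$ and $u\in\pi_D$, then*
$$\int_L\langle x\,\pi_D(f_1)u,\pi_D(f_2)u\rangle\,d^\times x=\int_N^*\langle n\,\pi_D(B_1)u,\pi_D(B_2)u\rangle\,\bar\psi(n)\,dn.$$

*Proof.* As a function of $y\in D$, the function $f_i^L\left(\left(\begin{smallmatrix}1&y\\&1\end{smallmatrix}\right)g\right)$ is the Fourier transform of $x\mapsto|\mathrm nx|^{-2}B_i^N(\mathrm{diag}(x,1)g)$. Let $R$ denote right translation. The Plancherel formula on $D$ gives
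$$\langle R(g)f_1^L,f_2^L\rangle_{L\backslash G}=\langle R(g)B_1^N,B_2^N\rangle_{N\backslash G}.\tag{7.1}$$
The left side of the lemma is the integral of (7.1) against $\langle gu,u\rangle$.

On the other hand,
$$\langle n\,\pi_D(B_1)u,\pi_D(B_2)u\rangle=\int_G\langle gu,u\rangle\int_GB_1(n^{-1}g'g)\overline{B_2(g')}\,dg'\,dg.$$
The Fourier transform in $n$ of the inner integral, evaluated at $\psi$, is the right side of (7.1). At nearby non-degenerate characters it has the same form, with Schwartz functions on $\mathcal Y$ that vary continuously. So it is integrable against $\langle gu,u\rangle$, locally uniformly in the character. We may therefore take the Fourier transform under the integral over $g$, which proves the lemma. ∎

Fix $u\neq0$. For $f\sim B$ put $\varphi=\pi_D(f)u$ and $\varphi^\flat=\pi_D(B)u$. Every vector occurs as a $\varphi$, and every vector occurs as a $\varphi^\flat$. Write the local measure of §1.2 as $dx=c_v\,d^\times x$. Lemma 7.1, applied to translates by $D^\times$, gives
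$$\mathcal B_v(\varphi,\Psi)=c_v\,\mathcal A_v(\varphi^\flat,\Psi).\tag{7.2}$$
So the convergence and continuation of $\mathcal B_v$ follow from Proposition 5.4.

For unramified data we have $c_v=\zeta_v(1)\zeta_v(2)$ and $\mathbf 1_K\sim c_v^{-1}\mathbf 1_{M_4(\mathcal O)}|\det|^2$. Then $\varphi^\flat=c_v^{-1}L(\frac12,\pi_v)\varphi$, and hence $\mathcal B_v^\natural=1$.

### 7.2. Proof of Theorems A and B for the linear period

Let $u\in\pi_D$ be factorizable, and let all data be unramified outside $S$. Choose $f_v\sim B_v$ for $v\in S$, and put $\varphi=\pi_D(f_S)u$ and $\varphi^\flat=\pi_D(B_S)u$. Outside $S$ take $f_v=\mathbf 1_{K_v}$ and $\xi_v=\mathbf 1_{M_4(\mathcal O_v)}$. Set
$$c=\prod_{v\in S}c_v=\frac{\prod_{v\in S}\zeta_v(1)}{\zeta^*(1)\zeta^S(2)}.$$
With $f^L$ defined by the Tamagawa measure, Poisson summation in the first row gives
$$\sum_{\gamma\in L(F)\backslash G(F)}f^L(\gamma g)=c\,|\det g|^2\int_{[N]}\sum_{X\in M_2(D)}\xi(n^{-1}Xg)\,\bar\psi(n)\,dn.$$

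Integrate both sides against $u(g)|\det g|^s$ over $[G]$, for $\mathrm{Re}\,s$ large. The term $X=0$ is killed by the character. The other singular $X$ contribute zero by cuspidality, as in [GJ, §12]. The invertible $X$ unfold to a Godement–Jacquet integral.

We continue to $s=0$, translate by the diagonal $D_{\mathbb A}^\times$, and integrate against $\Psi$. The result is
$$\mathcal P_D(\varphi,\Psi)=c\,L^S(\tfrac12,\pi)\,\mathcal S_D(\varphi^\flat,\Psi).\tag{7.3}$$

The local factors $L(\frac12,\pi_v)$ are finite, and $L(\frac12,\pi^\vee)=\overline{L(\frac12,\pi)}$. So (7.3) shows that $\mathcal P_D\ne0$ if and only if $L(\frac12,\pi)\ne0$ and $\mathcal S_D\ne0$. Part (2) of Theorem A now follows from part (1).

Finally, insert the first formula of Theorem B into (7.3) and use (7.2). We obtain
$$|\mathcal P_D(\varphi,\Psi)|^2=\frac18\,\frac{|L(\frac12,\pi)|^2}{\zeta^*(1)\zeta(2)}\,\mathcal L^{\rm Sha}\prod_v\mathcal B_v^\natural(\varphi_v,\Psi_v)=\frac18\,\mathcal L^{\rm lin}\prod_v\mathcal B_v^\natural(\varphi_v,\Psi_v).$$
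This completes the proof of Theorem B. ∎

## References

[AG] A. Aizenbud, D. Gourevitch, *Schwartz functions on Nash manifolds*, IMRN (2008).

[AP] A.-M. Aubert, R. Plymen, *Plancherel measure for GL(n,F) and GL(m,D): explicit formulas and Bernstein decomposition*, J. Number Theory 112 (2005).

[Ba] A. I. Badulescu, *Global Jacquet–Langlands correspondence, multiplicity one and classification of automorphic representations*, Invent. Math. 172 (2008).

[BR] A. I. Badulescu, D. Renard, *Unitary dual of GL(n) at archimedean places and global Jacquet–Langlands correspondence*, Compos. Math. 146 (2010).

[BK] J. Bernstein, B. Krötz, *Smooth Fréchet globalizations of Harish-Chandra modules*, Israel J. Math. 199 (2014).

[BP] R. Beuzart-Plessis, *Plancherel formula for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(E)$ and applications to the Ichino–Ikeda and formal degree conjectures for unitary groups*, Invent. Math. 225 (2021).

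[BLZZ] R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, *Isolation of cuspidal spectrum, with application to the Gan–Gross–Prasad conjecture*, Ann. of Math. 194 (2021).

[CG] A. Cauchi, A. Gutierrez Terradillos, *On periods and L-functions for $\mathrm{GL}_4\times\mathrm{GL}_2$*, arXiv:2602.14586.

[FJ] S. Friedberg, H. Jacquet, *Linear periods*, J. Reine Angew. Math. 443 (1993).

[GGP] W. T. Gan, B. Gross, D. Prasad, *Symplectic local root numbers, central critical L-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[GJ] R. Godement, H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260 (1972).

[Ha] T. Hales, *On the fundamental lemma for standard endoscopy: reduction to unit elements*, Canad. J. Math. 47 (1995).

[HK] M. Harris, S. Kudla, *On a conjecture of Jacquet*, in Contributions to automorphic forms, geometry, and number theory (2004).

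[He] G. Henniart, *Correspondance de Langlands et fonctions L des carrés extérieur et symétrique*, IMRN (2010).

[HII] K. Hiraga, A. Ichino, T. Ikeda, *Formal degrees and adjoint γ-factors*, J. Amer. Math. Soc. 21 (2008).

[Ic] A. Ichino, *Trilinear forms and the central values of triple product L-functions*, Duke Math. J. 145 (2008).

[II] A. Ichino, T. Ikeda, *On the periods of automorphic forms on special orthogonal groups and the Gross–Prasad conjecture*, Geom. Funct. Anal. 19 (2010).

[Ja] H. Jacquet, *Smooth transfer of Kloosterman integrals*, Duke Math. J. 120 (2003).

[JS] H. Jacquet, J. Shalika, *Exterior square L-functions*, in Automorphic forms, Shimura varieties, and L-functions II (1990).

[JZ] D. Jiang, L. Zhang, *Arthur parameters and cuspidal automorphic modules of classical groups*, Ann. of Math. 191 (2020).

[Ka] E. Kaplan, *Complementary results on the Rankin–Selberg gamma factors of classical groups*, J. Number Theory 146 (2015).

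[Ki] H. Kim, *Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$*, J. Amer. Math. Soc. 16 (2003).

[LM] E. Lapid, Z. Mao, *A conjecture on Whittaker–Fourier coefficients of cusp forms*, J. Number Theory 146 (2015).

[Li] Y. Liu, *Refined global Gan–Gross–Prasad conjecture for Bessel periods*, J. Reine Angew. Math. 717 (2016).

[MR] Z. Mao, S. Rallis, *A trace formula for dual pairs*, Duke Math. J. 87 (1997).

[MW] Z. Mao, C. Wan, *A relative trace formula for the orthogonal Gan–Gross–Prasad model and the proof of its fundamental lemma*, arXiv:2611.12724.

[PWZ] A. Pollack, C. Wan, M. Zydor, *On the residue method for period integrals*, Duke Math. J. 170 (2021).

[SV] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).

[Sh] H. Shimizu, *Theta series and automorphic forms on $\mathrm{GL}_2$*, J. Math. Soc. Japan 24 (1972).

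[Wa] J.-L. Waldspurger, *Sur les valeurs de certaines fonctions L automorphes en leur centre de symétrie*, Compos. Math. 54 (1985).

[Wal] N. Wallach, *Real reductive groups II*, Academic Press (1992).

[WZ] C. Wan, L. Zhang, *Periods of automorphic forms associated to strongly tempered spherical varieties*, Mem. Amer. Math. Soc. 1590 (2025).

[Ya] P. Yan, *Rankin–Selberg integrals for GSpin groups with application to the global Gan–Gross–Prasad conjecture*, arXiv:2508.09066.
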